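\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.6cm]{geometry}
\allowdisplaybreaks

\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Uniqueness and non-uniqueness of self-similar profiles to Smoluchowski's coagulation equation for kernels far from constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Smoluchowski's coagulation equation with the Brownian kernel has exactly one self-similar profile of given mass. The same holds for
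\[
K(x,y)=2+\eps\Big(\Big(\frac xy\Big)^{\alpha}+\Big(\frac yx\Big)^{\alpha}\Big)
\]
with any $\eps>0$ and $\alpha\in[0,1)$, and more generally for a class of kernels of degree zero that are convex in $\log(x/y)$. Uniqueness persists under small measurable perturbations of these kernels. The proof rests on a comparison principle, which also gives uniqueness for $x^{-p}y^q+x^qy^{-p}$ with $p,q\in[0,1)$ and for the free-molecular kernel. Some assumption on the shape of $K$ is necessary: there is a smooth kernel of degree zero, bounded between positive constants, with two profiles of the same mass.
\end{abstract}

\section{Introduction}

Smoluchowski's coagulation equation
\begin{equation}\label{eq:smol}
\partial_t\phi(\xi,t)=\frac12\int_0^\xi K(\xi-\eta,\eta)\phi(\xi-\eta,t)\phi(\eta,t)\dd\eta-\phi(\xi,t)\int_0^\infty K(\xi,\eta)\phi(\eta,t)\dd\eta
\end{equation}
governs the density $\phi$ of clusters of size $\xi>0$ when pairs of clusters merge at the rate $K$. In this paper a kernel is a measurable, positive and symmetric function on $(0,\infty)^2$ that is homogeneous of some degree $\gamma<1$. The two standard examples in aerosol physics are the Brownian and the free-molecular kernel,
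\begin{align}
K(x,y)&=(x^{1/3}+y^{1/3})(x^{-1/3}+y^{-1/3}),\label{eq:brown}\\
K(x,y)&=(x^{1/3}+y^{1/3})^2(x^{-1}+y^{-1})^{1/2}.\label{eq:free}
\end{align}

The scaling hypothesis predicts that solutions of \eqref{eq:smol} approach a self-similar solution which is determined by the mass. Self-similar solutions exist for many kernels, including \eqref{eq:brown} \cite{EMR05,FL05}, but their uniqueness is known in few cases. These are the solvable kernels \cite{MP04}, the diagonal kernel \cite{LNV18}, the kernels $(xy)^{-p}$ \cite{Lau18}, and small perturbations of the constant kernel. For the kernels $x^\alpha y^\beta+x^\beta y^\alpha$, Ca\~nizo and Mischler \cite{CM11} conjectured uniqueness and proved partial results in which certain moments are prescribed.

The perturbative results concern kernels of degree zero with
\begin{equation}\label{eq:pert}
K=2+\eps W,\qquad 0\le W\le\Omega_\alpha,\qquad \Omega_\alpha(x,y):=(x/y)^\alpha+(y/x)^\alpha .
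\end{equation}
Niethammer, Throm and Vel\'azquez \cite{NTV15}, correcting \cite{NV14}, proved uniqueness for small $\eps$ if $\alpha<1/2$ and $W$ is analytic with prescribed behaviour at the origin. Throm \cite{Thr21} extended this to continuous $W$ and $\alpha<1$, assuming $W\ge c\,\Omega_\alpha$ if $\alpha\ge1/2$. For bounded $W$ and small $\eps$, Ca\~nizo and Throm \cite{CT21} also proved convergence to the profile. None of these results reaches \eqref{eq:brown}, which corresponds to $\eps=1$ and $W=\Omega_{1/3}$. Our aim is to remove the smallness assumption for a natural class of kernels, and to show that it cannot be removed for all kernels.

A mass-conserving self-similar solution has the form $\phi(\xi,t)=\mathsf s^{-2}f(\xi/\mathsf s)$, where $\mathsf s'(t)=\mathsf s(t)^\gamma$. After one integration the equation for $f$ reads
\begin{equation}\label{eq:selfsim}
x^2f(x)=J_K[f,f](x),\qquad J_K[h,g](x):=\int_0^x\int_{x-y}^\infty yK(y,z)h(y)g(z)\dd z\dd y .
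\end{equation}
A \emph{profile} is a measurable function $f\ge0$ on $(0,\infty)$ with mass $\int xf\dd x\in(0,\infty)$ that satisfies \eqref{eq:selfsim} almost everywhere. If $f$ is a profile, then so is
\begin{equation}\label{eq:rescale}
f_\lambda(x):=\lambda^{-1-\gamma}f(x/\lambda),\qquad\lambda>0,
\end{equation}
and the mass is multiplied by $\lambda^{1-\gamma}$.

We state our assumptions in terms of $k(u):=K(\ee^u,1)$. For $\gamma=0$ this function is even. We assume that it is locally Lipschitz and that for some $a\in[0,1)$
\begin{equation}\label{eq:H0}
k''\ge a|k'|\quad\text{as distributions},\qquad |k'|<\frac{1+a}2\,k\quad\text{almost everywhere}.
\end{equation}

\begin{theorem}\label{Thm:zero}
Let $K_0$ be a kernel of degree zero that satisfies \eqref{eq:H0}.
\begin{enumerate}
\item[(i)] $K_0$ has exactly one profile of given mass.
\item[(ii)] For each $\alpha\in[0,1)$ there is $\eps_0>0$ such that every kernel $K$ of degree zero with
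\[
(1-\eps_0)K_0\le K\le K_0+\eps_0\Omega_\alpha
\]
has at most one profile of given mass.
\end{enumerate}
\end{theorem}

\begin{remark}
For $K_0=2+\eps\Omega_\alpha$ we have $k(u)=2+2\eps\cosh(\alpha u)$, and \eqref{eq:H0} holds with $a=\alpha$. Hence (i) applies for all $\eps>0$ and $\alpha\in[0,1)$, and in particular to \eqref{eq:brown}. The choice $a=0$ admits every convex $k$ with $|k'|<k/2$. Part (ii) with $K_0=2$ contains the uniqueness theorems of \cite{NTV15,Thr21}, and needs neither continuity of $W$ nor the bound $W\ge c\,\Omega_\alpha$.
\end{remark}

For general $\gamma$ we assume that $k$ is locally Lipschitz and that there are $a,b\ge0$ with $a+b<1$ and $b\ge\gamma$ such that, in the same senses as before,
\begin{equation}\label{eq:H}
k''+(a-b)k'-ab\,k\ge0,\qquad 2k'+(1+a-b)k>0 .
\end{equation}
For $\gamma=b=0$ this is equivalent to \eqref{eq:H0}.

\begin{theorem}\label{Thm:gamma}
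A kernel that satisfies \eqref{eq:H} with $b>\gamma$ has at most one profile of given mass. The same is true for the kernel \eqref{eq:free} and for $K(x,y)=x^{-p}y^q+x^qy^{-p}$ with any $p,q\in[0,1)$.
\end{theorem}

This includes the sum kernels $x^q+y^q$, and it proves the conjecture of \cite{CM11} for $\alpha\le0\le\beta$. On the other hand, uniqueness fails for general kernels.

\begin{theorem}\label{Thm:counter}
There is a kernel $K\in C^\infty((0,\infty)^2)$ of degree zero, bounded above and below by positive constants, that has two different profiles of the same mass.
\end{theorem}

\begin{remark}
A constant multiple of this kernel has the form \eqref{eq:pert} with $0\le W\le1$. So the bounds \eqref{eq:pert} alone do not give uniqueness for large $\eps$, and the scaling hypothesis is false for general bounded kernels. The example is not analytic, and we do not know whether the analyticity assumptions of \cite{NTV15} imply uniqueness for all $\eps$. We also do not treat product kernels of positive degree, or the convergence of time-dependent solutions.
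\end{remark}

The paper is organized as follows. In Section~\ref{Sec:ideas} we rewrite \eqref{eq:selfsim} and introduce an order on profiles. In Section~\ref{Sec:unique} we state two propositions and deduce Theorems~\ref{Thm:zero} and~\ref{Thm:gamma} from them. The propositions are proved in Sections~\ref{Sec:comp} and~\ref{Sec:compact}, and Theorem~\ref{Thm:counter} in Section~\ref{Sec:counter}. The Appendix contains the a priori estimates and the existence of profiles.

\section{Main ideas, definitions and notation}\label{Sec:ideas}

Integrals without limits extend over $(0,\infty)$. We write $M_j(h):=\int x^jh\dd x$ and $F_h(s):=\int_s^\infty h\dd x$.

\subsection{A second integration of the equation}

Define $D_s(x,y):=\min\{x,s\}+\min\{y,s\}-\min\{x+y,s\}$. Explicitly,
\begin{equation}\label{eq:D}
D_s(x,y)=\big(x-(s-y)_+\big)_+\quad\text{for }x\le s,\qquad D_s(x,y)=\min\{y,s\}\quad\text{for }x\ge s .
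\end{equation}
Thus $0\le D_s\le\min\{x,y,s\}$. Moreover $D_s=0$ if $x+y\le s$, and $D_s=s$ if $x,y\ge s$. Fubini's theorem gives
\[
s\int_s^\infty\frac{J_K[h,g]}{x^2}\dd x=\iint_{y+z>s}K(y,z)\Big(\min\{y,s\}-\frac{sy}{y+z}\Big)h(y)g(z)\dd y\dd z .
\]
Adding the same identity with $h$ and $g$ interchanged, we find that the equation $x^2h=J_K[h,g]+J_K[g,h]$ implies
\begin{equation}\label{eq:L}
\LL_gh(s):=\iint K(x,y)D_s(x,y)h(x)g(y)\dd x\dd y-sF_h(s)=0\qquad\text{for all }s>0 .
\end{equation}
In particular every profile satisfies
\begin{equation}\label{eq:weak}
sF_f(s)=\frac12\iint K(x,y)D_s(x,y)f(x)f(y)\dd x\dd y ,
\end{equation}
and any two solutions $f,g$ of \eqref{eq:selfsim} satisfy $\LL_{(f+g)/2}(f-g)=0$.

\subsection{An order on profiles}

Assume \eqref{eq:H} and let $\mu:=(1+a-b)/2$. Then $\mu>0$ and $\sigma:=b+\mu<1$. The second inequality in \eqref{eq:H} and the symmetry of $K$ give $-\mu K<x\partial_xK<(\gamma+\mu)K$. Hence
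\begin{equation}\label{eq:Kbound}
K(x,y)\le Cx^{-\mu}y^{\gamma+\mu}\qquad\text{for }x\le y .
\end{equation}
We use the spaces $X_j:=L^1((x^b+x^j)\dd x)$ for $j=1,2$. By \eqref{eq:Kbound} we have $KD_s\le C_s(x^b+x)(y^b+y)$, so $\LL_gh$ is defined for $g,h\in X_1$.

Let $\Theta:=x\partial_x$ and $\T:=(\Theta+a)(\Theta-b)$. The first inequality in \eqref{eq:H} says that $\T K(\cdot,y)\ge0$. The solution of $\T G=0$ with $G(1)=0$ and $G'(1)=1$ is
\[
G(x):=\frac{x^b-x^{-a}}{a+b}\quad\text{if }a+b>0,\qquad G(x):=\log x\quad\text{if }a=b=0 .
\]
For $h\in X_1$ we set
\[
N_h(s):=\int_s^\infty G(x/s)h(x)\dd x .
\]
This function is $C^1$. It determines $h$, because inserting the definition of $G$ gives
\begin{equation}\label{eq:FN}
F_h(s)=-sN_h'(s)+(a-b)N_h(s)-ab\int_s^\infty N_h(t)\frac{\dd t}t .
\end{equation}
If $h\ge0$, then $s^bN_h(s)$ is non-increasing and tends to zero at infinity. If $h\in X_2$, then $N_h(s)=o(s^{-2})$ as $s\to\infty$. At the origin, dominated convergence gives
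\begin{equation}\label{eq:asym1}
N_h(s)/G(1/s)\to M_b(h)\qquad\text{as }s\to0 .
\end{equation}
If $b=0$, then $G(x/s)=G(1/s)+s^aG(x)$, and $|G(x/s)|\le s^a|G(x)|$ for $x<s<1$. Therefore every $h\in Y:=L^1((1+|G|+x^2)\dd x)$ satisfies
\begin{equation}\label{eq:asym2}
N_h(s)=G(1/s)M_0(h)+s^a\Big(\int Gh\dd x+o(1)\Big)\qquad\text{as }s\to0 .
\end{equation}

We order profiles by $N_f\le N_g$. This is a generalized convex order in the sense of \cite{KS66}; primitives of solutions of \eqref{eq:smol} were compared earlier in \cite{FL06}. The key observation is that $\T(KD_s)\ge0$ away from $x=s$. It follows that \eqref{eq:L}, read as an equation for $N_h$, obeys a maximum principle. We can then apply the sliding method \cite{BN91} to the family \eqref{eq:rescale}.

\subsection{A priori estimates}

The following standard estimates do not use \eqref{eq:H}. They are proved in the Appendix.

\begin{lemma}\label{Lem:apriori}
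Let $f$ be a profile for a kernel $K$ of degree $\gamma$.
\begin{enumerate}
\item[(a)] $F_f(s)>0$ for all $s>0$.
\item[(b)] Suppose that $K\ge c$ on $[2/3,1]^2$. Then $M_b(f)<\infty$ whenever $b\in[0,1]$ and $b>\gamma$. If $\gamma=0$ and $M_1(f)=1$, then $F_f(s)\le C\log^2(\ee/s)$ for $s\le1$, where $C$ depends only on $c$.
\item[(c)] If $K\ge c(x^\gamma+y^\gamma)$, then $M_\gamma(f)\le1/c$. If $\gamma=0$, then $M_0(f)=\frac12\iint Kff$.
\item[(d)] Suppose that \eqref{eq:Kbound} holds with some $\mu\in[0,1)$, and that $\gamma+\mu\le\sigma$ for some $\sigma\in[0,1)$. Then each $M_j(f)$ with $j\ge1$ is bounded in terms of $j$, these constants, $M_{1-\mu}(f)$ and $M_1(f)$.
\end{enumerate}
\end{lemma}

\section{Uniqueness of self-similar profiles}\label{Sec:unique}

\subsection{Main estimates}

The first proposition says that the order cannot be lost along a path of solutions, except at the origin.

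\begin{proposition}[Comparison principle]\label{Prop:comp}
Assume \eqref{eq:H}. For $\tau\in[0,1]$ let $h_\tau,g_\tau\in X_2$ satisfy
\[
\LL_{g_\tau}h_\tau=0,\qquad g_\tau\ge0,\qquad F_{g_\tau}>0,\qquad \sup_\tau\|g_\tau\|_{X_2}<\infty .
\]
Suppose that $N_{h_\tau}(s)$ is continuous in $(\tau,s)$, and that there is $s_0>0$ with $N_{h_\tau}<0$ on $(0,s_0]$ for all $\tau$. If $N_{h_0}\le0$, then $N_{h_1}\le0$.
\end{proposition}

The second proposition is needed only for Theorem~\ref{Thm:zero}(ii). There we may increase $\alpha$, so we assume $\alpha\ge(1+a)/2$. Then $K_0\le C\Omega_\alpha$ by \eqref{eq:Kbound}. If $K_0$ is constant we take $a=0$. We use the norm
\[
\|h\|_*:=\int(x^{1-\alpha}+x^2)|h|\dd x .
\]

\begin{proposition}[Compactness]\label{Prop:compact}
Let $K_0$ satisfy \eqref{eq:H0}, and let $f$ be its profile of mass one. Let $K_n$ be kernels of degree zero with $(1-\eps_n)K_0\le K_n\le K_0+\eps_n\Omega_\alpha$, where $\eps_n\to0$. Let $f^n\ne g^n$ be profiles for $K_n$ whose masses tend to one. Then a subsequence of $(f^n-g^n)/\|f^n-g^n\|_*$ converges in $\|\cdot\|_*$ to some $h\in Y$, and $\LL_fh=0$ for the kernel $K_0$.
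\end{proposition}

\subsection{Proof of Theorem~\ref{Thm:zero}(i) and Theorem~\ref{Thm:gamma}}

The existence statement is contained in Lemma~\ref{Lem:exist}. For uniqueness we assume \eqref{eq:H}. If $b=\gamma$ we also assume $K\ge c(x^\gamma+y^\gamma)$. This holds under \eqref{eq:H0}, since $k$ is then even and convex. By Lemma~\ref{Lem:apriori} all profiles belong to $X_2$. Let $f$ and $g$ be profiles. It suffices to show that $g$ is a rescaling of $f$.

\medskip\noindent\textbf{Step 1.} We claim that
\begin{equation}\label{eq:order}
N_f<N_g\ \text{ near }0\qquad\Longrightarrow\qquad N_f\le N_g\ \text{ on }(0,\infty).
\end{equation}
Put $f_0:=0$, $h_\tau:=f_\tau-g$ and $g_\tau:=(f_\tau+g)/2$. Then $\LL_{g_\tau}h_\tau=0$, and $g_\tau$ is bounded in $X_2$ because $b\ge\gamma$. We have $N_{f_\tau}(s)=\tau^{-\gamma}N_f(s/\tau)$. This is at most $C\tau^{2-\gamma}s^{-2}$, which gives continuity at $\tau=0$. It is also at most $N_f(s)$, since $s^bN_f(s)$ is non-increasing and $b\ge\gamma$. Hence $N_{h_\tau}<0$ near $0$, on an interval independent of $\tau$. As $N_{h_0}=-N_g\le0$, Proposition~\ref{Prop:comp} yields \eqref{eq:order}.

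\medskip\noindent\textbf{Step 2: the case $b>\gamma$.} Since $M_b(f_\lambda)=\lambda^{b-\gamma}M_b(f)$, we can rescale $f$ so that $M_b(f)=M_b(g)$. For $\lambda<1$, \eqref{eq:asym1} and \eqref{eq:order} give $N_{f_\lambda}\le N_g$. Letting $\lambda\to1$ we get $N_f\le N_g$. By symmetry $N_f=N_g$, and so $f=g$.

\medskip\noindent\textbf{Step 3: the case $b=\gamma$.} Now $M_\gamma$ is invariant under rescaling. Suppose that $M_\gamma(f)<M_\gamma(g)$. Then \eqref{eq:asym1} and \eqref{eq:order} give $N_{f_\lambda}\le N_g$ for every $\lambda>0$. Evaluating at $s=\lambda$ we find $\lambda^\gamma N_g(\lambda)\ge N_f(1)>0$, which is false for large $\lambda$. Thus all profiles have the same moment $M_\gamma$.

\medskip\noindent\textbf{Step 4: the case $b=\gamma=0$.} For constant $K$ the profiles are the rescalings of $(2/K)\ee^{-x}$ \cite{MP04}. Otherwise $k'(u_0)<0$ for some $u_0<0$. Since $\ee^{au}k'(u)$ is non-decreasing, we get $k'(u)\le-c\,\ee^{-au}$ for $u<u_0$. Integration gives
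\begin{equation}\label{eq:grow}
K(x,1)\ge c|G(x)|-C\qquad\text{for }x\le1 .
\end{equation}
By Lemma~\ref{Lem:apriori}(c), $\int K(x,y)f(x)\dd x$ is finite for some $y$. So $f\in Y$, and likewise $g\in Y$.

By Step 3 we have $M_0(f)=M_0(g)=:M_0$. The function $\lambda\mapsto\int Gf_\lambda=\int G(\lambda x)f(x)\dd x$ is continuous and strictly increasing. Its range is $(-\infty,M_0/a)$, where $M_0/0:=\infty$, and this range contains $\int Gg$. We can therefore rescale $f$ so that $\int Gf=\int Gg$. For $\lambda<1$, \eqref{eq:asym2} then shows that $N_{f_\lambda}<N_g$ near $0$. We conclude as in Step 2.

\medskip\noindent\textbf{Step 5: the examples.} Let $k(u)=\ee^{-pu}+\ee^{qu}$, so that $\gamma=q-p$. If $p>0$, we take $a=p$ and any $b\in[0,q]$ with $q-p<b<1-p$. Such a $b$ exists, \eqref{eq:H} holds, and Step 2 applies. If $p=q=0$ the kernel is constant.

If $p=0<q$, then \eqref{eq:H} holds with $a=0$ and $b=q=\gamma$. By Step 3 all profiles have the same moment $M_q$. Ca\~nizo and Mischler \cite{CM11} proved that two profiles for $x^q+y^q$ with the same mass and the same moment $M_q$ coincide. (Their profiles are ours divided by $1-q$, and are required to satisfy $\iint xyKff<\infty$, which holds here.)

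For \eqref{eq:free} we have $\gamma=1/6$ and
\[
w:=k'/k=\tfrac1{12}+\tfrac13\tanh(u/6)+\tfrac14\tanh(u/2)>-\tfrac12 .
\]
We take $a=b=1/5$ and have to check that $w'+w^2\ge1/25$. Since $w'>0$, this is clear if $|w|\ge1/5$. Otherwise $\frac7{12}|\tanh(u/6)|\le|w-\frac1{12}|\le\frac{17}{60}$. Hence $|\tanh(u/6)|\le\frac12$ and $w'\ge\frac1{18}\cdot\frac34=\frac1{24}$.\qed

\subsection{Proof of Theorem~\ref{Thm:zero}(ii)}

Suppose that the statement is false. Proposition~\ref{Prop:compact} then gives $h\in Y$ with $\LL_fh=0$, $\|h\|_*=1$ and $M_1(h)=0$. We show that no such $h$ exists.

We first produce the solution that comes from rescaling. Apply Proposition~\ref{Prop:compact} with $K_n=K_0$ to the pairs $f_{\lambda_n},f$, where $\lambda_n\downarrow1$. We obtain $\zeta\in Y\setminus\{0\}$ with $\LL_f\zeta=0$. Testing the convergence with $x$ shows that $(\lambda_n-1)/\|f_{\lambda_n}-f\|_*$ tends to $M_1(\zeta)$. Testing it with $G(x/s)_+$ then gives
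\[
N_\zeta(s)=M_1(\zeta)\,s^a\int_s^\infty x^{-a}f\dd x .
\]
As $\zeta\neq0$, we have $M_1(\zeta)>0$ and $N_\zeta>0$. Since $f\in Y$, the function $s^{-a}N_\zeta(s)$ has a finite positive limit as $s\to0$.

Proposition~\ref{Prop:comp}, applied with $h_\tau=\tau v-(1-\tau)\zeta$ and $g_\tau=f$, shows that for $v\in Y$
\begin{equation}\label{eq:linorder}
\LL_fv=0\ \text{ and }\ N_v<0\ \text{ near }0\qquad\Longrightarrow\qquad N_v\le0\ \text{ on }(0,\infty).
\end{equation}
If $M_0(h)<0$, then by \eqref{eq:asym1} this applies to $v=h+t\zeta$ for every $t>0$, which is impossible as $N_\zeta>0$. The same argument applies to $-h$, so $M_0(h)=0$. By \eqref{eq:asym2}, the quotient $N_h/N_\zeta$ now has a finite limit $t_0$ at the origin. Applying \eqref{eq:linorder} to $h-t\zeta$ for $t>t_0$, and to $t\zeta-h$ for $t<t_0$, we get $h=t_0\zeta$. Finally $M_1(h)=0$ forces $t_0=0$, a contradiction.\qed

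\section{The comparison principle -- Proof of Proposition~\ref{Prop:comp}}\label{Sec:comp}

We assume \eqref{eq:H} throughout this section.

\begin{lemma}\label{Lem:touch}
Let $g,h\in X_1$ with $g\ge0$. Suppose that $N_h\le0$ on $(0,\infty)$ and that $N_h(s)=0$ for some $s>0$. Then $\LL_gh(s)\le0$. If $\LL_gh(s)=0$ and $F_g(s)>0$, then $N_h=0$ on $(0,s]$.
\end{lemma}

\begin{proof}
Since $N_h'(s)=0$, formula \eqref{eq:FN} gives $F_h(s)\ge0$. Fix $y$ and let $\Phi(x):=K(x,y)D_s(x,y)$. In the sense of distributions in $\log x$,
\begin{equation}\label{eq:key}
\T\Phi=D_s\,\T K+\big(2\Theta K+(1+a-b)K\big)\,x\partial_xD_s+K\,x^2\partial_x^2D_s .
\end{equation}
By \eqref{eq:D}, the function $D_s(\cdot,y)$ is non-negative, non-decreasing and convex on each of the intervals $(0,s)$ and $(s,\infty)$. So \eqref{eq:H} shows that all three terms are non-negative away from $x=s$. Thus $\T\Phi$ is the sum of a measure $P_y\ge0$ and an atom of some weight $c_y$ at $s$.

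Near the origin we have $|\Phi|+|\Theta\Phi|\le Cx^{1-\mu}$, and $1-\mu>b$. Hence, if we apply the variation of constants formula from a point $x_0$ and let $x_0\to0$, the boundary terms vanish. This gives
\[
\Phi(x)=\int G(x/t)_+\,P_y(\mathrm dt)+c_y\,G(x/s)_+ .
\]
We integrate against $h$. Fubini's theorem applies because $\Phi h$ and $G(\cdot/s)_+h$ are integrable and $P_y\ge0$. Using $N_h(s)=0$ we obtain $\int\Phi h=\int N_h\dd P_y$. Therefore
\[
\LL_gh(s)=\int g(y)\int N_h\dd P_y\dd y-sF_h(s)\le0 .
\]
If equality holds and $F_g(s)>0$, then $\int N_h\dd P_y=0$ for some $y>s$. For this $y$ we have $D_s(x,y)=x$ on $(0,s)$, so the middle term in \eqref{eq:key} is positive almost everywhere on $(0,s)$. Hence $N_h$ vanishes there.
\end{proof}

The next lemma excludes a loss of the order at infinity.

\begin{lemma}\label{Lem:tail}
For each $R>0$ there is $s_1>0$ with the following property. Let $g,h\in X_2$ satisfy $g\ge0$, $\|g\|_{X_2}\le R$ and $\LL_gh=0$. If $N_h\le0$ on $(0,s_1]$, then $N_h\le0$ on $(0,\infty)$.
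\end{lemma}

\begin{proof}
Let $\eta(x):=x^{-3}\one_{\{x>1\}}$. Then $\eta\in X_1$, $N_\eta>0$, and $N_\eta(s)=cs^{-2}$ for $s\ge1$. For $s\ge2$, \eqref{eq:Kbound} gives
\[
K(x,y)D_s(x,y)\le Cx^{1-\mu}y^\sigma\one_{\{y\ge s/2\}}\qquad\text{for }x\le y .
\]
Consequently $\LL_g\eta(s)\le CRs^{\sigma-2}-1/(2s)$. Since $\sigma<1$, we can choose $s_1$ such that $\LL_g\eta(s)<0$ for $s\ge s_1$.

Suppose that $N_h$ is positive somewhere. As $N_h=o(s^{-2})$, the quotient $N_h/N_\eta$ attains a positive maximum $t$ at some $s>s_1$. Lemma~\ref{Lem:touch} applies to $h-t\eta$ and gives $0\ge\LL_g(h-t\eta)(s)=-t\LL_g\eta(s)>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:comp}]
The set $\mathcal I:=\{\tau:N_{h_\tau}\le0\}$ is closed and contains $0$. Let $\tau\in\mathcal I$. Then $N_{h_\tau}<0$ everywhere, since by Lemma~\ref{Lem:touch} a zero would force $N_{h_\tau}=0$ near the origin. Let $s_1\ge s_0$ be as in Lemma~\ref{Lem:tail} with $R=\sup_\tau\|g_\tau\|_{X_2}$. For $\tau'$ close to $\tau$ we have $N_{h_{\tau'}}<0$ on $[s_0,s_1]$ by continuity, and on $(0,s_0]$ by assumption. Lemma~\ref{Lem:tail} shows that $\tau'\in\mathcal I$. So $\mathcal I$ is also open, and $\mathcal I=[0,1]$.
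\end{proof}

\section{Compactness and the boundary layer -- Proof of Proposition~\ref{Prop:compact}}\label{Sec:compact}

In this section $\alpha\in[1/2,1)$ and $\Omega:=\Omega_\alpha$. All kernels have degree zero, and constants do not depend on $n$.

\begin{lemma}\label{Lem:compact}
Let $c\le K_n\le C\Omega$ and $\sup|K_n-K|/\Omega\to0$. Let $u_n,v_n$ be bounded in $L^1((1+x^2)\dd x)$ and satisfy
\[
x^2u_n=J_{K_n}[u_n,v_n]+J_{K_n}[v_n,u_n].
\]
Then $(u_n)$ is precompact for $\|\cdot\|_*$. If $u_n$ and $v_n$ converge in this norm, their limits satisfy the same equation with kernel $K$. In particular, a sequence of profiles for $K_n$ with masses tending to one has a subsequence that converges to a profile of mass one for $K$.
\end{lemma}

\begin{proof}
We write $J_K[u,v](x)=\iint yK(y,z)\one_{\{y<x<y+z\}}u(y)v(z)\dd y\dd z$. For $|K|\le\Omega$ and $J:=J_K[u,v]$ this gives
\begin{align*}
\int(1+x^{1-\alpha})|J|\dd x&\le\iint yz\big(1+(y+z)^{1-\alpha}\big)\Omega\,|u||v|\le C\|u\|_*\|v\|_*,\\
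\int_{\mathbb R}|J(x+t)-J(x)|\dd x&\le2|t|^{1-\alpha}\iint yz^\alpha\,\Omega\,|u||v|\le C|t|^{1-\alpha}\int(1+y^2)|u|\int(1+z^2)|v| .
\end{align*}
The first estimate bounds $\int x^{3-\alpha}|u_n|$. As $\int|u_n|$ is also bounded, small and large $x$ contribute uniformly little to $\|u_n\|_*$. The second estimate gives compactness in $L^1_{\rm loc}(0,\infty)$ by the Riesz--Kolmogorov theorem. The first estimate also allows us to pass to the limit in the equation. For profiles we take $v_n=u_n/2$; the required bounds are given by Lemma~\ref{Lem:apriori}(c) and (d).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:compact}]
By Lemma~\ref{Lem:compact} and Theorem~\ref{Thm:zero}(i), both $f^n$ and $g^n$ converge to $f$ in $\|\cdot\|_*$. If $K_0$ is constant, then $\int K_0f=2$, and we fix $q\in(1+\alpha,2)$. Otherwise $K_0(x,1)\to\infty$ as $x\to0$ by \eqref{eq:grow}, and we put $q:=3$. In both cases there is $\delta\in(0,1)$ such that for large $n$
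\begin{equation}\label{eq:absorb}
\int_\delta^\infty K_n(x,y)f^n(y)\dd y\ge q\qquad\text{for all }x<\delta ,
\end{equation}
and the same holds for $g^n$.

\medskip\noindent\textbf{Step 1:} $f^n,g^n\le Cx^{q-2}$ on $(0,\delta/4)$. By \eqref{eq:weak} and Lemma~\ref{Lem:apriori}(c),
\begin{equation}\label{eq:small}
\int_0^sf^n=\frac12\iint K_n\Big(1-\frac{D_s}s\Big)f^nf^n,\qquad\text{where }1-\frac{D_s(x,y)}s\ge\Big(1-\frac xs\Big)_+ .
\end{equation}
Let $A(s):=\int_0^s(s-x)f^n\dd x$ and $s\le\delta$. We restrict the double integral to $\{x<s,\ y>\delta\}$ and its mirror image. With \eqref{eq:absorb} this gives $sA'\ge qA$. Hence $A(s)\le Cs^q$, and $\int_0^sf^n\le A(2s)/s\le Cs^{q-1}$ for $s\le\delta/2$. Restricting \eqref{eq:small} to $\{x<s/2\}$ instead, we obtain for $x<\delta/4$
\[
x^2f^n(x)\le x\int_0^x\int K_n(y,z)f^n(y)f^n(z)\dd z\dd y\le4x\int_0^{2x}f^n\le Cx^q .
\]

\noindent\textbf{Step 2.} Let $h_n:=(f^n-g^n)/\|f^n-g^n\|_*$. We show that
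\begin{equation}\label{eq:layer}
|h_n(x)|\le Cx^{q-2-\alpha}\qquad\text{for }x<\delta/4 .
\end{equation}
As in \cite{NTV15,Thr21}, we treat the loss term with an integrating factor. Put $v:=(f^n+g^n)/2$ and $\beta(x):=\int K_n(x,y)v(y)\dd y$. By \eqref{eq:absorb} and Step 1 we have $q\le\beta\le Cx^{-\alpha}$ on $(0,\delta)$. The equation $x^2h_n=J_{K_n}[h_n,v]+J_{K_n}[v,h_n]$ can be written as $x^2h_n=U+S$ with
\[
U(x):=\int_0^xy\beta h_n\dd y,\qquad S(x):=J_{K_n}[v,h_n](x)-\iint_{y+z<x}yK_n(y,z)h_n(y)v(z)\dd y\dd z .
\]
Let $x\le\delta/4$. Then $|U(x)|\le C$. Using Step 1, $q>1+\alpha$ and $\alpha\ge1/2$, we estimate
\begin{align*}
|J_{K_n}[v,h_n](x)|&\le C\int|h_n(z)|\int_{(x-z)_+}^xy^{q-1}\Omega(y,z)\dd y\dd z\\
&\le Cx^{q-\alpha}\int_x^\infty z^\alpha|h_n|\dd z+Cx^{q-1+\alpha}\int_0^xz^{1-\alpha}|h_n|\dd z\le Cx^{q-\alpha}.
\end{align*}
The second term in $S$ is bounded by
\[
C\int_0^xy|h_n(y)|\int_0^xz^{q-2}\Omega(y,z)\dd z\dd y\le Cx^{q-1+\alpha}\int_0^xy^{1-\alpha}|h_n|\dd y\le Cx^{q-\alpha}.
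\]
Thus $|S(x)|\le Cx^{q-\alpha}$. Now $xU'=\beta(U+S)$. With $E(x,t):=\exp(-\int_x^t\beta(r)\dd r/r)\le(x/t)^q$ we get
\[
U(x)=E(x,\delta/4)\,U(\delta/4)-\int_x^{\delta/4}\frac{\beta(t)}tE(x,t)S(t)\dd t .
\]
We have $E(x,t)\,t^{q-\alpha}\le x^{q-\alpha}E(x,t)^{\alpha/q}$, and the integral of $\beta(t)t^{-1}E(x,t)^{\alpha/q}$ over $(x,\delta/4)$ is at most $q/\alpha$. Hence $|U(x)|\le Cx^{q-\alpha}$, which proves \eqref{eq:layer}.

\medskip\noindent\textbf{Step 3.} By \eqref{eq:layer} and the choice of $q$, the sequence $h_n$ is bounded in $Y$. (Recall that $a=0$ if $K_0$ is constant.) By Lemma~\ref{Lem:compact} a subsequence converges to some $h$ with $x^2h=J_{K_0}[h,f]+J_{K_0}[f,h]$. Fatou's lemma gives $h\in Y$, and \eqref{eq:L} gives $\LL_fh=0$.
\end{proof}

\section{A kernel with two profiles -- Proof of Theorem~\ref{Thm:counter}}\label{Sec:counter}

Fix a smooth function $\chi\colon\mathbb R\to[0,1]$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. For large $L$ and $\rho\in[1,3]$ we define
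\[
K_\rho(x,y):=2-(2-\ee^{-L})\,\chi(|u|-L)\,\chi(\rho L-|u|),\qquad u=\log(x/y).
\]
Then $\ee^{-L}\le K_\rho\le2$. We have $K_\rho=2$ if $|u|\le L$ or $|u|\ge\rho L$, and $K_\rho=\ee^{-L}$ if $L+1\le|u|\le\rho L-1$.

The following picture motivates the construction, but is not used in the proof. The bulk of a profile is close to $\ee^{-x}$. It sends a mass flux of order $\ee^{-2L}$ to sizes below $\ee^{-L}$, which hardly interact with it. This mass may drift down to the size $\ee^{-\rho L}$, where the bulk absorbs it again. Alternatively it may sustain a second population, which captures most small clusters before they get there. For $\rho$ slightly below $2$ both situations are possible.

Throughout this section $f$ is a profile of mass one for $K=K_\rho$. We write
\[
F:=F_f,\qquad m(s):=\int_0^sxf\dd x,\qquad \ell:=L\ee^{-L}.
\]
Constants and $o$-terms refer to $L\to\infty$ and are uniform in $\rho$ and $f$.

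\begin{proposition}\label{Prop:barrier}
If $L$ is sufficiently large, the following holds.
\begin{enumerate}
\item[(a)] If $\rho\le1.95$, then $m(\ell)\ne\ee^{-1.97L}$.
\item[(b)] If $\rho\ge1.95$, then $m(\ell)\ne\ee^{-1.8L}$. If $\rho=3$, then $m(\ell)>\ee^{-1.8L}$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{Thm:counter}]
Fix a large $L$. By Lemma~\ref{Lem:exist} each $K_\rho$ has a profile of mass one. Suppose that it is unique for every $\rho\in[1,3]$. Then $m(\ell)$ is a continuous function of $\rho$ by Lemma~\ref{Lem:compact}. For $\rho=1$ we have $K_\rho=2$ and $f=\ee^{-x}$, so $m(\ell)\le\ell^2<\ee^{-1.97L}$. By (a) this inequality persists up to $\rho=1.95$. Starting from $\rho=3$ instead, (b) gives $m(\ell)>\ee^{-1.8L}$ at $\rho=1.95$. This is a contradiction.
\end{proof}

\subsection{Preliminary estimates}

Lemma~\ref{Lem:apriori}(b) and (d), the latter with $\mu=\sigma=0$, give
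\begin{equation}\label{eq:unif}
m(s)\le\int_0^sF\le Cs\log^2(\ee/s)\quad\text{for }s\le1,\qquad M_j(f)\le C_j\quad\text{for }j\ge1 .
\end{equation}
Multiplying \eqref{eq:selfsim} by the derivative of a Lipschitz function $\varphi$ and integrating, we obtain
\begin{equation}\label{eq:tag}
\int x^2\varphi'f\dd x=\iint yK(y,z)\big(\varphi(y+z)-\varphi(y)\big)f(y)f(z)\dd y\dd z .
\end{equation}
We also need a lower bound on the number of clusters. Let
\[
J^>(r):=\int_0^r\int_r^\infty yK(y,z)f(y)f(z)\dd z\dd y .
\]

\begin{lemma}\label{Lem:number}
For $0<s<r\le\infty$ and $p>1/r$ we have
\[
\int_s^rf\dd x\ge\frac{p\,m(r)}{1+p\,m(r)}-p\,m(s)-p\,J^>(r)\big(1+\log(pr)\big),
\]
where the last term is omitted if $r=\infty$.
\end{lemma}

\begin{proof}
Let $g:=f\one_{(0,r)}$ and $B(p):=\int(1-\ee^{-px})g\dd x$. Since $K\le2$, equation \eqref{eq:selfsim} gives $x^2g\le J_2[g,g]+J^>(r)\one_{(0,r)}$, where $J_2$ belongs to the constant kernel $2$. We multiply by the non-negative function $-\partial_x\big((1-\ee^{-px})/x\big)$ and integrate. This yields
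\[
B-pB'\le B^2+p\min\{1,pr\}J^>(r).
\]
So $\psi:=B/p$ satisfies $-\psi'\le\psi^2+\min\{r,1/p\}J^>(r)$ and $\psi(0+)=m(r)$. The function $\psi_0:=m(r)/(1+p\,m(r))$ solves $-\psi_0'=\psi_0^2$ with the same initial value. Hence
\[
(\psi_0-\psi)'\le-(\psi_0+\psi)(\psi_0-\psi)+\min\{r,1/p\}J^>(r),
\]
and therefore $\psi_0-\psi\le J^>(r)(1+\log(pr))$. It remains to note that $B(p)\le p\,m(s)+\int_s^rf$.
\end{proof}

The choice $r=\infty$, $s=1/L$, $p=\sqrt L$ gives $F(1/L)\ge1-o(1)$. We also have $F(L)\le1/L$. Since $K=2$ on $[\ell,L]^2$, equation \eqref{eq:weak} gives $F(\ell)\ge(F(\ell)-F(L))^2$, and so $F(\ell)\le1+2/L$. Altogether
\begin{equation}\label{eq:bulk}
n_0:=\int_{1/L}^Lf\dd x=1+o(1),\qquad F(\ell)=1+o(1).
\end{equation}

\subsection{Proof of Proposition~\ref{Prop:barrier}(a)}

Suppose that $\rho\le1.95$ and $m(\ell)=\ee^{-1.97L}$. Let $d:=\ee^{-1.95L}/L$, so that $m(\ell)/d=o(1)$. We use \eqref{eq:tag} with
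\[
\varphi(x):=x^{-1.99}\quad\text{for }x\ge\ell,\qquad\varphi(x):=\ell^{-1.99}\big(\max\{x,d\}/\ell\big)^{0.005}\quad\text{for }x\le\ell ,
\]
and put $I:=\int x\varphi f\dd x$.

For $y\in Z:=(0,d]\cup[\ell,1/L]$ and $z\in[1/L,L]$ we have $K(y,z)=2$ and $\varphi(y+z)\le L^2$. These pairs contribute at most $-2n_0\int_Zy\varphi f+CL^2$ to the right-hand side of \eqref{eq:tag}. Among the other pairs only those with $y<\ell$ can contribute a positive amount. For them,
\[
\varphi(y+z)-\varphi(y)\le\varphi(y)z/d\quad\text{if }z\le\ell,\qquad \varphi(y+z)\le z\varphi(z)/\ell\quad\text{if }z>\ell .
\]
So they contribute at most $4I\,m(\ell)/d=o(1)I$. It follows that
\[
0.005\int_d^\ell x\varphi f-1.99\int_\ell^\infty x\varphi f+2n_0\int_Zx\varphi f\le CL^2+o(1)I .
\]
Since $2n_0\to2$ and $\int_{1/L}^\infty x\varphi f\le L^2$, we conclude that $I\le CL^2$. On $(0,\ell]$ we have $\varphi\ge\varphi(d)\ge\ee^{1.985L}$. Hence $m(\ell)\le CL^2\ee^{-1.985L}$, a contradiction.\qed

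\subsection{Proof of Proposition~\ref{Prop:barrier}(b)}

Suppose that $\rho\ge1.95$ and $m(\ell)\le\ee^{-1.8L}$. We set
\[
r:=\ee^{-1.4L},\qquad\ell':=\ee^{-L}/L^2,\qquad\delta:=\ee^{-(\rho-0.01)L}\le\ee^{-1.94L}.
\]

\noindent\textbf{Step 1: a lower bound for $m(\delta)$.} Let $\varphi$ be continuous, with $\varphi=1$ on $(0,r]$ and $-x\varphi'=q(x)\varphi$ on $(r,\infty)$. Here $q:=0.01$ on $(r,\ell')$ and $q:=2.01$ on $(\ell',\infty)$. Put $I:=\int_r^\infty x\varphi f\dd x$. By \eqref{eq:bulk},
\begin{equation}\label{eq:Ilow}
I\ge\varphi(L)\,n_0/L=\ee^{-2.014L+o(L)}.
\end{equation}
We have $F(r)\le F(\ell)+m(\ell)/r=1+o(1)$, so the integral of $f$ over $(r,\infty)\setminus[1/L,L]$ is $o(1)$. Moreover $K(y,z)=\ee^{-L}$ for $y\in(r,\ell')$ and $z\in[1/L,L]$. Therefore
\[
\int_r^\infty K(y,z)f(z)\dd z\le q(y)-0.01+o(1)\qquad\text{for all }y>r .
\]
In \eqref{eq:tag} we bound $\varphi(y)-\varphi(y+z)$ by $\varphi(y)$ if $z>r$, and by $3\varphi(y)z/r$ if $z\le r$. Distinguishing also the cases $y>r$ and $y\le r$, we obtain
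\[
\int_r^\infty q\,x\varphi f\le\int_r^\infty\big(q-0.01+o(1)\big)x\varphi f+\frac{6m(r)}r\big(I+m(r)\big)+J^>(r).
\]
Since $m(r)/r\le\ee^{-0.4L}$, this gives
\begin{equation}\label{eq:IJ}
I\le C\big(J^>(r)+\ee^{-2.2L}\big).
\end{equation}
We split $J^>(r)$ according to the ratio $z/y$.
\begin{itemize}
\item If $z\le\ee^{L+1}y$, then $z\in(r,\ee^{1-0.4L})$. On this interval $z\varphi(z)$ first increases and then decreases, and the values at the endpoints show that $z\varphi(z)\ge\ee^{-1.61L+o(L)}$. The contribution is at most $m(r)\,\ee^{1.61L+o(L)}I=o(1)I$.
\item If $\ee^{L+1}y<z<\ee^{\rho L-1}y$, then $K=\ee^{-L}$. The contribution is at most $\ee^{-L}m(r)F(r)\le2\ee^{-2.8L}$.
\item If $z\ge\ee^{\rho L-1}y$, then $y\le\delta$ or $z\ge\ee^{0.01L-1}$. By \eqref{eq:unif} with $j=300$, the contribution is at most $3m(\delta)+C\ee^{-3L}$.
\end{itemize}
Together with \eqref{eq:IJ} we find $I+J^>(r)\le C(m(\delta)+\ee^{-2.2L})$. In view of \eqref{eq:Ilow} and \eqref{eq:unif} this implies
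\begin{equation}\label{eq:supply}
m(\delta)\ge\ee^{-2.02L},\qquad I+J^>(r)\le\ee^{-1.93L}.
\end{equation}
For $\rho=3$ the first inequality contradicts \eqref{eq:unif}. This proves the second claim in (b).

\medskip\noindent\textbf{Step 2: an upper bound for $m(\delta)$.} Suppose now that $m(\ell)=\ee^{-1.8L}$. By \eqref{eq:supply} we have $m(\ell)-m(r)\le I/\varphi(\ell)\le\ee^{-1.92L}$, so $m(r)\ge\frac12\ee^{-1.8L}$. We apply Lemma~\ref{Lem:number} with $p=L\ee^{1.8L}$ and $s=s_1:=\ee^{-1.8L}/L^4$. By \eqref{eq:unif} and \eqref{eq:supply} it gives
\[
\int_{s_1}^rf\dd x\ge1-o(1).
\]
Let $s_2:=\ee^{-2.4L}$. Then $K=2$ on $[s_2,r]^2$. For almost every $s\in(s_2,s_1)$, equation \eqref{eq:selfsim} therefore yields
\[
sm'(s)=J_K[f,f](s)\ge2\int_{s_2}^syf\dd y\int_{s_1}^rf\dd z\ge1.99\big(m(s)-m(s_2)\big).
\]
Hence $m(s)\le m(s_2)+\ee^{-1.8L}(s/s_1)^{1.99}$ on this interval. Taking $s=\ee^{-1.94L}\ge\delta$ and using \eqref{eq:unif} for $m(s_2)$, we obtain $m(\delta)\le\ee^{-2.07L}$. This contradicts \eqref{eq:supply}.\qed

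\section{Appendix}

\subsection{Proof of Lemma~\ref{Lem:apriori}}

We write $F=F_f$. This function is finite because the mass is finite.

(a) If $F(s)=0$, then \eqref{eq:weak} gives $F(s/2)=0$, since $KD_s>0$ on $(s/2,\infty)^2$. Iterating, we get $f=0$, which is excluded.

(b) On $[2s/3,s]^2$ we have $KD_s\ge cs^{1+\gamma}/3$. So \eqref{eq:weak} gives $(F(2s/3)-F(s))^2\le Cs^{-\gamma}F(s)$, and hence
\[
\sqrt{F(2s/3)}\le\sqrt{F(s)}+Cs^{-\gamma/2}.
\]
We sum this over $s=(2/3)^i$, starting from $F(1)\le M_1(f)$. For $s\le1$ it follows that $F$ is bounded if $\gamma<0$, that $F(s)\le C\log^2(\ee/s)$ if $\gamma=0$, and that $F(s)\le Cs^{-\gamma}$ if $\gamma>0$. This implies the claims.

(c) Restricting \eqref{eq:weak} to $x,y>s$ gives $F(s)\ge cF(s)\int_s^\infty x^\gamma f$, and we divide by $F(s)>0$. The identity follows from \eqref{eq:weak}, because $D_s/s$ increases to $1$ as $s\downarrow0$.

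(d) Let $j>1$. We multiply \eqref{eq:weak} by $s^{j-2}$ and integrate over $(1,\infty)$. For $x\le y$ we have
\[
K(x,y)\int_1^\infty D_s(x,y)\,s^{j-2}\dd s\le C_j\,x^{1-\mu}y^{\sigma+j-1}\one_{\{y>1/2\}} .
\]
Therefore
\[
\int_1^\infty(x^j-1)f\dd x\le C_jM_{1-\mu}(f)\int_{1/2}^\infty y^{j-(1-\sigma)}f\dd y .
\]
The claim follows by induction along $j=1+i(1-\sigma)$, $i\in\mathbb N$.\qed

\subsection{Existence of profiles}

\begin{lemma}\label{Lem:exist}
Every continuous kernel of degree zero with $c\le K\le C\Omega_\mu$ for some $\mu\in[0,1)$ has a profile of mass one.
\end{lemma}

\begin{proof}
It suffices to treat bounded kernels. The general case then follows from Lemma~\ref{Lem:compact}, applied to $K_n=\min\{K,n\}$ with $\alpha>\max\{\mu,1/2\}$.

For $c\le K\le C$ we use the dynamical fixed point argument of \cite{EMR05,FL05}. Let $\mathcal Z$ be the set of non-negative measures $\nu$ on $(0,\infty)$ with $M_1=1$, $M_0\le2/c$ and $M_2\le C$. It is non-empty and convex, and it is compact for the weak convergence of $x\nu$. For bounded kernels, \eqref{eq:smol} has a unique global mass-conserving solution for initial data in $\mathcal Z$ \cite{Nor99}. In self-similar variables this defines a semigroup $\nu\mapsto\nu_t$ with
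\[
\frac{\mathrm d}{\mathrm dt}\int\psi\dd\nu_t=\int(\psi-x\psi')\dd\nu_t+\frac12\iint K\big(\psi(x+y)-\psi(x)-\psi(y)\big)\dd\nu_t\dd\nu_t .
\]
Here $\dot M_0\le M_0-\frac c2M_0^2$ and $\dot M_2\le C-M_2$, so $\mathcal Z$ is invariant. For $\psi\in C_c^2(0,\infty)$ the last integrand, divided by $xy$, is bounded and continuous. Hence limits of solutions in $\mathcal Z$ are solutions, and by uniqueness the semigroup is continuous on $[0,\infty)\times\mathcal Z$.

By the Schauder--Tychonoff theorem there are orbits of period $2^{-n}$ for all $n$, and any limit point $\nu$ of these is stationary. Taking $\psi=x\varphi$ we see that $x^2\nu-J_K[\nu,\nu]\dd x$ is a constant multiple of Lebesgue measure. Both measures are finite, so the constant is zero. Thus $\nu$ has a density, which is a profile.
\end{proof}

\end{document}
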